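# Universal circles without flows, and Euler classes without circle actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed hyperbolic 3-manifolds with two properties. First, they carry a depth one taut foliation with a minimal universal circle that comes from no pseudo-Anosov flow. This disproves a conjecture of Landry, Minsky and Taylor. Second, they have an even cohomology class of dual Thurston norm one that is the Euler class of no action on the circle. This answers a question of Yazdi.

## 1. Introduction

Let $M$ be a closed oriented hyperbolic 3-manifold and $\Gamma=\pi_1M$. Taut foliations, pseudo-Anosov flows and quasigeodesic flows all give actions of $\Gamma$ on a circle [CD, Fe, Ca]. We settle two realization problems about such actions.

**Universal circles.** Calegari and Dunfield, following Thurston, proved that every taut foliation $\mathcal F$ of $M$ has a universal circle [CD]. Landry, Minsky and Taylor proved that if a pseudo-Anosov flow $\varphi$ is almost transverse to $\mathcal F$, then the boundary $\partial\mathcal O_\varphi$ of its orbit space is a universal circle for $\mathcal F$. They conjectured that, when $\mathcal F$ is not $\mathbb R$-covered, this gives a bijection between such flows, up to orbit equivalence, and universal circle actions, up to semiconjugacy [LMT, Conjecture 1.5].

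Injectivity follows from [BFM]. The strongest result on surjectivity is due to Landry and Taylor [LT], extending Huang [Hu]. It covers finite depth foliations almost transverse to a flow without perfect fits. For non-$\mathbb R$-covered Anosov foliations, Buckminster and Taylor showed that the leftmost universal circle is not the circle of the given Anosov flow [BT]. Buckminster then gave evidence that it comes from another flow [Bu].

**Theorem A.** *There are infinitely many closed hyperbolic 3-manifolds $M$ with a smooth, depth one, non-$\mathbb R$-covered taut foliation having a universal circle $S$ such that:*

1. *the action of $\Gamma$ on $S$ is faithful, and every orbit is dense;*
2. *this action is not semiconjugate to the action on $\partial\mathcal O_\varphi$ for any pseudo-Anosov flow $\varphi$ on $M$, whether almost transverse to the foliation or not.*

*Both statements persist in every finite cover.*

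**Euler classes.** Thurston conjectured that every even integral class of dual Thurston norm one is the Euler class of a taut foliation [Th]. Yazdi and Gabai–Yazdi disproved this [Y1, GY]. Liu proved that every $M$ has a finite cover in which it fails even for weakly fillable contact structures [Li]. These results do not exclude circle actions. Yazdi asked whether the weaker statement for circle actions holds [Y1], [Y2, Question 7.2].

**Theorem B.** *Each of the manifolds constructed for Theorem A has a class $a\in 2H^2(M;\mathbb Z)$ of dual Thurston norm one such that no homomorphism $\Gamma\to\mathrm{Homeo}^+(S^1)$ has Euler class $a$, even in real cohomology.*

The circle action of a taut foliation, pseudo-Anosov flow or quasigeodesic flow has the same Euler class as that structure. So $a$ is realized by none of them. In particular, we get a new disproof of Thurston's conjecture, using neither the fully marked surface theorem nor Floer homology.

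**Method.** Our proof of Theorem A shares some features with the work of Buckminster and Taylor [BT]. They split the circle bundle at infinity of an Anosov foliation into two parts. One is parametrized by an orbit space and foliated by markers, which determine the sections there. The other is a thin seam, where universal circles can differ. They detect the difference through the fixed points of a single group element.

A similar splitting appears in a book of $I$-bundles. The markers come from vertical annuli in the pages, and the seam lies at the ends of the bindings. Theorem A holds because sections can be rerouted at the seam in a way that no flow allows. Theorem B holds because there is no freedom away from the bindings.

The rerouting is a discrete version of the leftmost sections of [CD]. Universal circles are also assembled from saturated pieces in [Hu, LT], and solid torus guts also underlie the examples in [Y1].

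## 2. Regluing universal circles

Let $\mathcal F$ be a cooriented taut foliation of $M$ with a leafwise hyperbolic metric. Let $L$ be the leaf space of $\widetilde{\mathcal F}$, and let $E_\infty=\bigcup_{\lambda\in L}\partial\lambda$ be the circle bundle at infinity. Two leaves are *comparable* if a transversal joins them. A map of oriented circles is *monotone* if it is continuous, has degree one and has connected fibres.

A *universal circle* is an oriented circle $S$ with an orientation-preserving $\Gamma$-action and monotone maps $\pi_\lambda:S\to\partial\lambda$ such that:

- **(U1)** $\pi_{\gamma\lambda}\circ\gamma=\gamma\circ\pi_\lambda$ for all $\gamma\in\Gamma$.
- **(U2)** The map $S\times L\to E_\infty$ is continuous.
- **(U3)** If $\lambda,\mu$ are incomparable, then $S=\pi_\lambda^{-1}(p)\cup\pi_\mu^{-1}(q)$ for some points $p,q$.

The *core* of $\pi_\lambda$ is the set where it is not locally constant. Axiom (U3) says that this core lies in one closed gap of $\pi_\mu$. In particular $q$ is unique, and so is $p$. Remark 8 treats the convention with open gaps.

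A leaf $\lambda$ *sees* an arc if $\pi_\lambda$ is nonconstant on it. The universal circle is *minimal* if every open arc is seen by some leaf.

A nontrivial element $h$ preserving a leaf $\lambda$ acts on it as a hyperbolic isometry, since $M$ is compact. Write $h^+_\lambda$ and $h^-_\lambda$ for its attracting and repelling points.

**Lemma 1 (markers).** *Suppose $h\ne1$ preserves every leaf in an interval $I\subset L$, and let $s\in S$. If $\pi_\lambda(s)=h_\lambda^+$ for one $\lambda\in I$, then this holds for all $\lambda\in I$.*

*Proof.* Attracting and repelling points persist under perturbation, so $h^+$ and $h^-$ are disjoint continuous sections over $I$. Let $s'$ be an accumulation point of $h^{-n}s$ as $n\to\infty$. Then $\pi_\lambda(s')=h^+_\lambda$ if $\pi_\lambda(s)=h^+_\lambda$, and $\pi_\lambda(s')=h^-_\lambda$ otherwise. By (U2), only one of these cases occurs on $I$. ∎

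Let $\Sigma$ be a nonempty finite union of compact leaves. Call the lifts of its components *cuts*, and call the closures of their complementary regions in $\widetilde M$ *pieces*. Pieces and cuts are the vertices and edges of a countable tree.

**Proposition 2 (regluing).** *Given a universal circle $S$, there is a minimal universal circle $S'$ with the following properties.*

*(a) For each piece $X$ there are monotone maps $S\to C_X\leftarrow S'$ to a circle. For every leaf $\mu\subset X$, both $\pi_\mu$ and $\pi'_\mu$ factor through the same monotone map $C_X\to\partial\mu$.*

*(b) For each cut $\lambda$, every fibre $A$ of $\pi'_\lambda$ is the union of an initial closed subarc $A^-$ and a terminal closed subarc $A^+$, possibly degenerate, meeting in one point. No leaf on the positive side of $\lambda$ sees $A^-$. No leaf on the negative side sees $A^+$.*

*There is also such a circle with $A^+$ initial and $A^-$ terminal.*

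*Proof.* Let $\widetilde S$ be the universal cover of $S$, with deck translation $T$. Lift each $\pi_\mu$ to a map from $\widetilde S$ onto the universal cover $R_\mu$ of $\partial\mu$.

For a piece $X$, identify two points of $\widetilde S$ if they have the same image in $R_\mu$ for all $\mu\subset X$. The equivalence classes are compact intervals, so the quotient $R_X$ is a line. Put $C_X=R_X/T$. The maps $R_X\to R_\mu$ are nondecreasing surjections with compact fibres.

A *thread* is a point $s\in\prod_XR_X$ whose coordinates on the two sides of each cut $\lambda$ have the same image in $R_\lambda$. A thread therefore has a value $s_\mu\in R_\mu$ at every leaf.

Given a piece $X$ and a point of $R_X$, define a *special thread based at $X$* by propagating outward through the tree. On crossing a cut in the positive direction, take the least point of the relevant fibre. On crossing in the negative direction, take the greatest.

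**Step 1: no turns.** Suppose a path in the tree crosses distinct cuts $\lambda_1,\dots,\lambda_n$. Suppose one special thread is based before $\lambda_1$, another is based after $\lambda_n$, and they agree on all intermediate pieces. We claim that all the cuts are crossed in the same direction.

Otherwise some intermediate piece $X$ lies on the negative side of both $\lambda_i$ and $\lambda_{i+1}$, or on the positive side of both. These two leaves are then incomparable. In the first case, the common value $r\in R_X$ is the greatest point of its fibre over each of them. So neither projection is constant on any interval $[r,r']$ with $r'>r$. This contradicts (U3). The second case is symmetric.

**Step 2: special threads are totally ordered coordinatewise.** Suppose $s_X>t_X$ and $s_Y<t_Y$, with $X$ and $Y$ as close as possible. By this choice and monotonicity, $s=t$ on all cuts and pieces strictly between $X$ and $Y$.

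The threads agree on the first cut but differ at $X$, so one of them is based on the $X$ side of that cut. Likewise one is based on the $Y$ side of the last cut, and it must be the other thread.

By Step 1 and symmetry, we may assume the path from $X$ to $Y$ crosses every cut positively. The thread based on the $X$ side takes the least possible value at $Y$. The other takes the greatest possible value at $X$. So the first thread is the smaller at both pieces, a contradiction.

**Step 3: the circle.** Let $\mathcal R$ be the closure of the set of special threads. It is totally ordered and surjects onto each $R_X$. By surjectivity, there is a third element between any two distinct elements.

The order interval $[s,Ts]$ is compact and metrizable, and its order is closed and dense. Hence it is an arc. Its $T$-translates cover $\mathcal R$, so $S'=\mathcal R/T$ is a circle. The construction is equivariant, so $\Gamma$ acts on $S'$.

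The projections $S'\to C_X\to\partial\mu$ give (a) and (U1). Distinct threads differ at some leaf, which gives minimality.

Let $L_X$ be the set of leaves in $X$. The map $S\times L_X\to E_\infty$ descends continuously to $C_X\times L_X$. The sets $L_X$ form a locally finite closed cover of $L$, so (U2) holds for $S'$.

**Step 4: axiom (U3).** Let $\lambda,\mu$ be incomparable. Take a shortest path of pieces $X_0,\dots,X_n$ with $\lambda\subset X_0$ and $\mu\subset X_n$. Let $\lambda_1,\dots,\lambda_n$ be its cuts, and put $\lambda_0=\lambda$ and $\lambda_{n+1}=\mu$.

Each cut $\lambda_i$ separates $\lambda_{i-1}$ from $\lambda_{i+1}$. If all consecutive pairs were comparable, the sequence would be monotone in $L$, and $\lambda,\mu$ would be comparable. So some pair $\lambda_i,\lambda_{i+1}\subset X_i$ is incomparable. Write $C_{X_i}=A_1\cup A_2$, where $A_1$ is the fibre over some $p'\in\partial\lambda_i$ and $A_2$ is the fibre over some $q'\in\partial\lambda_{i+1}$. Propagate $p'$ and $q'$ away from $X_i$ to get $p\in\partial\lambda$ and $q\in\partial\mu$.

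Consider a special thread, modulo $T$.

- If $i\ge1$ and it is based on the $\lambda$ side of $\lambda_i$, then its value in $C_{X_i}$ is an endpoint of a fibre over $\partial\lambda_i$. This value is not interior to $A_1$, so it lies in $A_2$. Hence the thread has value $q$ at $\mu$.
- Symmetrically, if $i<n$ and it is based on the $\mu$ side of $\lambda_{i+1}$, then it has value $p$ at $\lambda$.
- Otherwise it propagates from $X_i$ towards both $X_0$ and $X_n$. Its value in $C_{X_i}$ lies in $A_1$ or $A_2$, so it has value $p$ at $\lambda$ or value $q$ at $\mu$.

This alternative is a closed condition, so it holds on all of $S'$.

**Step 5: property (b).** Given $p\in R_\lambda$, let $t$ be the thread obtained by propagating $p$ in both directions. It is special, and can be regarded as based on either side of $\lambda$.

Let $s\ne t$ be a special thread based on the negative side, with $s_\lambda=p$. Then $s=t$ on the whole positive side. Let $Y$ be a piece nearest to $\lambda$ at which they differ. Then $s$ is based beyond the last cut on the path from $\lambda$ to $Y$. By Step 1, this path crosses every cut negatively. Hence $s_Y<t_Y$, and $s<t$.

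Symmetrically, special threads through $p$ based on the positive side are at least $t$, and agree with $t$ on the negative side. Special threads are dense, so the splitting of the fibre at $t$ has property (b).

For the last statement, exchange "least" and "greatest". ∎

## 3. The manifolds

### A book with four pages

Let
$$Q=\{z\in\mathbb C:\ |\operatorname{Re}z^2|\le1,\ |\operatorname{Im}z^2|\le1\},\qquad u=\operatorname{Re}z^2.$$
This octagon has two *top* sides, where $u=1$, and two *bottom* sides, where $u=-1$. Its four *vertical* sides are parametrized by $u\in[-1,1]$. Give $Q\times S^1$ the coordinates $(z,\theta)$.

Let $P$ be an annulus with a handle added, so $P$ is a torus with two holes. Choose a smooth map $\theta:P\to S^1$ that is the angular coordinate near $\partial P$ and is constant on the handle. Let $c$ be a nonseparating simple closed curve in the handle.

Take two copies of $Q\times S^1$, called *bindings*. For each vertical side $\sigma$ of $Q$, take a *page* $P\times[-1,1]$, with second coordinate $u$. Glue its two vertical annuli to the two copies of $\sigma\times S^1$, matching $\theta$ and $u$. The resulting *book* is orientable, and its two bindings receive opposite orientations. Its boundary consists of two top and two bottom surfaces, each of genus three.

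Let $\beta$ be smooth, positive on $(-1,1)$, and vanishing to infinite order at $\pm1$. For a sign $\epsilon$, put
$$\alpha_\epsilon=du+\epsilon\,\beta(u)\,d\theta.$$
This form vanishes nowhere. It defines a cooriented foliation tangent to the boundary. The interior leaves are components of the level sets of the circle-valued submersion $\epsilon\theta+\int du/\beta$. They are noncompact and accumulate only on the boundary.

### A book with ten pages

Label the vertices of a decagon counterclockwise by $\mathbb Z/10$. The diagonals $36$, $16$ and $18$ cut it into four quadrilaterals. Assign them signs as follows.

| Quadrilateral | Vertices, counterclockwise | Sign $\epsilon$ |
|---|---|---|
| $q_1$ | $1,2,3,6$ | $+$ |
| $q_2$ | $3,4,5,6$ | $-$ |
| $q_3$ | $1,6,7,8$ | $-$ |
| $q_4$ | $1,8,9,10$ | $+$ |

For each quadrilateral take a book, foliated with the given sign. Label the vertical sides of its $Q$ counterclockwise by the vertices, so that top sides run from an odd label to an even one.

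Each diagonal $ij$ then labels a top surface of one book and a bottom surface of another. Glue these, using the identity of $P$ on pages $i$ and $j$ and matching $\theta$. Call the resulting compact leaf $\Sigma_{ij}$.

We obtain a manifold $W$ with two bindings $V,V'$, each a disc times $S^1$, and ten pages of the form $P\times(\text{interval})$. Orient $W$ by the product orientation of $V$. Its boundary surfaces $\Sigma_{k,k+1}$ are top for odd $k$ and bottom for even $k$. Each has two *binding curves*, the cores of its intersections with $V$ and $V'$.

### Closing up

Fix $m\ge3$. For each odd $k$, we glue $\Sigma_{k,k+1}$ to $\Sigma_{k+1,k+2}$, preserving the orientations of leaves. This gives a closed oriented manifold $M$ with a smooth depth one foliation $\mathcal F$. It is taut, because it has no torus leaves. Call the five glued surfaces the *outer leaves*.

Let $b$ be the homology class of the core of $V$, oriented by $\theta$. The core of $V'$ has the same class. Regard $c$ as a curve in page 1.

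We choose the gluing maps so that:

- **(M1)** $b=mc$ in $H_1(M;\mathbb Z)$, and some homomorphism $\eta:H_1(M;\mathbb Z)\to\mathbb Z$ has $\eta(c)=1$.
- **(M2)** On each outer leaf, any binding curve from one side and any binding curve from the other side together fill the leaf.

To do so, first glue page $k+1$ to itself and page $k$ to page $k+2$ by the identity of $P$. The resulting manifold $M_0$ folds onto $P$. Hence homomorphisms $H_1(M_0)\to\mathbb Z$ take arbitrary values on the pair $b,c$.

Represent the primitive class $b-mc$ by a simple closed curve $v$ on $\Sigma_{12}$, and compose the gluing map there with a Dehn twist along $v$. This is an integral Dehn surgery on $v$. Some homomorphism takes $[v]$ to $1$, so the meridian of $v$ is null-homologous in its exterior. The new first homology is therefore $H_1(M_0)/\langle b-mc\rangle$, which gives (M1).

Finally, compose each gluing map with a high power of a pseudo-Anosov map acting trivially on homology. This preserves (M1) and gives (M2).

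### The universal cover

Call the lifts of the outer leaves *walls*. They cut $\widetilde M$ into *chambers*, each a copy of $\widetilde W$. From here through Section 5, pages and bindings mean their lifts. Two top walls of one chamber are incomparable, so $\mathcal F$ is not $\mathbb R$-covered.

The pages and bindings of a chamber are the vertices of a tree. Those meeting a given wall form a subtree. Two pages at a common binding meet at most one common wall. Hence:

$$\text{two distinct walls of a chamber meet at most one common page.}\tag{1}$$

**Lemma 3.** *$M$ is hyperbolic.*

*Proof.* The manifold is Haken, so it suffices to exclude subgroups isomorphic to $\mathbb Z^2$. Recall that if $\mathbb Z^2$ acts on a tree and no nontrivial element fixes an unbounded set, then there is a global fixed point.

Suppose an element preserves two walls of a chamber. By (1), it preserves a page or binding meeting the first wall. So its axis in that wall crosses no lift of a binding curve of that chamber. By (M2), no nontrivial element preserves three consecutive walls in the tree of chambers. Thus any $\mathbb Z^2$ preserves a chamber.

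No nontrivial element preserves two bindings of a chamber, since none preserves two boundary lines of $\widetilde P$. Thus the $\mathbb Z^2$ preserves a page or binding. Their stabilizers are free, a contradiction. ∎

## 4. Ten arcs

Let $B$ be a binding, and let $g$ generate its stabilizer. Each side or diagonal $ij$ of the decagon determines a $g$-invariant lift $\lambda_{ij}$ of a compact leaf. The strip $B\cap\lambda_{ij}$ separates the part of $\lambda_{ij}$ in page $i$ from the part in page $j$. Let $D_{ij}$ be the component of $\partial\lambda_{ij}\setminus\operatorname{Fix}(g)$ on the side of page $i$.

**Lemma 4.** *In any universal circle $S$ for $\mathcal F$, the arc $J_i=J_i(B)=\pi_{\lambda_{ij}}^{-1}(D_{ij})$ is independent of $j$. The arcs $J_1,\dots,J_{10}$ are distinct components of $S\setminus\operatorname{Fix}(g)$. If $B$ covers $V$, they satisfy the four cyclic orders*
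$$(1,2,3,6),\quad(3,6,5,4),\quad(1,8,7,6),\quad(1,8,9,10).\tag{2}$$

*Proof.* Each $\pi_{\lambda_{ij}}^{-1}(D_{ij})$ is a $g$-invariant open arc without fixed points. So it is a component of $S\setminus\operatorname{Fix}(g)$.

Since $\theta$ is constant on $c$, the vertical annulus over $c$ in each page of $W$ is foliated by circles. Lift it to a strip in page $i$ at $B$, invariant under an element $h_i$. Then $h_i$ preserves every leaf crossing this strip, including all the leaves $\lambda_{ij}$. By Lemma 1, some $x_i\in S$ projects to $h_i^+$ in all these leaves.

The homomorphism $\theta_*:\pi_1W\to\mathbb Z$ vanishes on $h_i$ but not on $g$. So these elements have no common power, and by discreteness they have no common ideal fixed point in a leaf. Hence $h_i^+\in D_{ij}$, and $x_i\in\pi_{\lambda_{ij}}^{-1}(D_{ij})$ for each $j$. This proves independence of $j$.

Let $i\ne k$, and let $\lambda,\mu$ be the top walls meeting pages $i,k$. If $\lambda=\mu$, then clearly $J_i\ne J_k$. Otherwise these walls are incomparable. The points $p,q$ in (U3) are unique, hence fixed by $g$. So $J_i$ misses $\pi_\lambda^{-1}(p)$. It therefore lies in $\pi_\mu^{-1}(q)$, which misses $J_k$.

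For the cyclic orders, let $\mu$ be a leaf that meets $B$ and covers an interior leaf of one of the four books. Its sheet in $B$ is a graph over $Q\cap\{|u|<1\}$. Since $\alpha_\epsilon(\partial_\theta)=\epsilon\beta$, projection to $Q$ preserves orientation exactly when $\epsilon=+$.

From the centre of this sheet draw four otherwise disjoint rays in $\mu$. The ray labelled $i$ enters page $i$ and then follows an $h_i$-invariant line to $h_i^+$. These four endpoints are distinct. Indeed, a common power of two of the $h_i$ would preserve two pages at $B$, hence $B$ itself, and $\theta_*$ rules this out. So the endpoints have the cyclic order of the rays, and the points $x_i$ have the same order. The signs in the table now give (2). ∎

We will use the following consequence of Proposition 2(b).

**(∗)** *Suppose (b) holds at $\lambda$, and $J_i(B)$ lies in a fibre $A$ of $\pi_\lambda$. If some $\lambda_{ij}$ is on the positive side of $\lambda$, then $J_i(B)\subset A^+$. The same holds with the signs reversed.*

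Indeed, $J_i$ is the full preimage of an open arc of $\partial\lambda_{ij}$. So $\lambda_{ij}$ sees every initial and terminal segment of $J_i$, whereas it does not see $A^-$.

### The circle $S$

Fix a binding $B_0$ covering $V$. Start with any universal circle, which exists by [CD], and apply Proposition 2 four times. By (a), each application preserves the cyclic order of arcs defined by leaves in a single piece. We compute the new orders from (2) and (∗).

1. Reglue along $\Sigma_{36}$, putting the $q_2$ side first. The fibre between $J_6$ and $J_3$ then contains the arcs $5,4$ followed by $1,2$. This gives the order $(1,2,3,6,5,4)$.
2. Reglue along $\Sigma_{18}$, putting the $q_3$ side first. This gives $(1,8,7,6,9,10)$ and preserves the order from step 1.
3. Reglue along $\Sigma_{16}$, putting the $q_3$ side first. Between $J_1$ and $J_6$ we get $8,7$ followed by $2,3$. Between $J_6$ and $J_1$ we get $9,10$ followed by $5,4$.
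4. Reglue along the union of the outer leaves, with either choice of side. This preserves the order of all ten arcs.

From now on $S$ denotes the result. It is a minimal universal circle, it satisfies (b) at every wall, and the arcs $J_i(B_0)$ have cyclic order
$$\boxed{(1,8,7,2,3,6,9,10,5,4).}\tag{3}$$

**Lemma 5.** *Every open arc of $S$ is seen by a wall. Every finite index subgroup of $\Gamma$ acts on $S$ with all orbits dense.*

*Proof.* An open arc $I$ is seen by some leaf $\lambda$. Every point of $\lambda$ is within bounded leafwise distance of a lift of one of the circles over $c$. To see this, leave a binding along a level curve of $u$ with $\theta$ constant, and then move through a page along the lift of a bounded path in $P$.

These circles have bounded length, so their lifts are uniformly close to the corresponding axes in $\lambda$. The endpoints of these axes are therefore dense in $\partial\lambda$.

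Choose one such endpoint $h^+_\lambda$ in the interior of $\pi_\lambda(I)$. Some point of $I$ projects to $h_\lambda^+$ and some other point does not. The element $h$ preserves an interval of leaves from $\lambda$ to a wall. By Lemma 1, that wall sees $I$.

Now let $K\subset S$ be nonempty, closed, and invariant under a finite index subgroup. For each wall $\mu$ we have $\pi_\mu(K)=\partial\mu$, because a closed surface group acts minimally on its boundary. An open arc seen by $\mu$ contains a whole fibre of $\pi_\mu$, so it meets $K$. Thus $K=S$. ∎

### Which walls see which arcs

Let $B$ be any binding. "Behind" a wall of its chamber means on the side away from the chamber. We define three families of sets.

- $Y_k$ is the closure of the component of the chamber minus $B$ that contains the interior of page $k$.
- $Z_k=Z_k(B)$ is the union of $Y_k$ and the half-spaces behind the walls contained in $Y_k$.
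- $U_k$ is the closed half-space behind $\lambda_{k,k+1}$.

The closed sets
$$Z_1,\ U_1,\ Z_2,\ U_2,\ \dots,\ Z_{10},\ U_{10}\tag{4}$$
cover $\widetilde M\setminus B$, and only cyclically consecutive sets meet. Each wall is contained in one of them.

**Lemma 6.** *Let $\mu$ be a wall.*

*(i) If $\mu\subset Z_k$, then $\mu$ does not see $S\setminus J_k$.*

*(ii) If $\mu\subset U_k$, then $\mu$ sees neither component of $S\setminus(J_k\cup J_{k+1})$.*

*Proof.* Let $B'\ne B$ be a binding in the same chamber. Suppose the path from $B$ to $B'$ leaves $B$ through page $k$ and reaches $B'$ through page $i$. We claim that
$$S\setminus J_k(B)\subset J_i(B').\tag{5}$$
If $B$ and $B'$ adjoin the same page, take a wall meeting that page. The axes of their stabilizers in this wall are disjoint and have distinct endpoints. The two open ideal arcs facing each other cover its boundary circle, and taking preimages gives (5). The general case follows by induction along the path, because distinct arcs at one binding are disjoint.

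(i) The wall $\mu$ equals, or lies behind, a wall $\lambda\subset Y_k$. Let $B'$ be the binding meeting $\lambda$ that is closest to $B$. The page $i$ at $B'$ that leads towards $B$ does not meet $\lambda$. By Lemma 4, $\pi_\lambda$ maps $J_i(B')$ to a single fixed point of the stabilizer of $B'$.

The walls defining $J_i(B')$ lie on the chamber side of $\lambda$. By (∗) and (b), no leaf behind $\lambda$ sees $J_i(B')$ either. Now apply (5).

(ii) Put $\lambda=\lambda_{k,k+1}$. Each of the two components is a fibre $\pi_\lambda^{-1}(\xi)$, where $\xi$ is fixed by $g$. So we may assume $\mu\ne\lambda$.

By (M2), the axis of $g$ in $\lambda$ crosses a sequence of bindings $B_n$ of the chamber behind $\lambda$, heading towards $\xi$. Let $i_n$ label the page of $\lambda$ at $B_n$ on the side away from $\xi$. Then $\pi_\lambda^{-1}(\xi)$ misses $J_{i_n}(B_n)$.

The wall $\mu$ equals, or lies behind, a wall $\lambda'\ne\lambda$ of that chamber. By (1), the subtree of $\lambda'$ has bounded projection to the ray through the $B_n$. Hence $\mu\subset Z_{i_n}(B_n)$ for large $n$. Apply (i) at $B_n$. ∎

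**Proposition 7.** *The element $g$ has exactly ten fixed points in $S$, the endpoints of the $J_k$. Suppose $k$ and $l$ have distance at least $3$ in $\mathbb Z/10$, and let $I\subset J_k$ and $I'\subset J_l$ be nondegenerate compact arcs. If $h\in\Gamma$ satisfies $hI\subset I$ and $hI'\subset I'$, then $h=1$.*

*Proof.* By Lemma 6, no wall sees an arc disjoint from all the $J_k$. By Lemma 5, the complement of their union has empty interior. This proves the first assertion.

Put $G_k=U_{k-1}\cup Z_k\cup U_k$. By Lemma 6, every wall that sees a subarc of $J_k$ lies in $G_k$. Choose walls $\mu,\mu'$ seeing $I,I'$, and a path $\delta$ of finite length joining them. For all $n\ge0$, the wall $h^n\mu$ sees $h^nI\subset J_k$, and $h^n\mu'$ sees $h^nI'\subset J_l$. So $h^n\delta$ joins $G_k$ to $G_l$.

By the cyclic arrangement (4), such a path either meets $B$, or crosses some $U_j$ from $Z_j$ to $Z_{j+1}$ or the reverse. Here one can take $j=k+1$ or $j=k-2$.

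In the second case, the path contains two points of the wall $\lambda_{j,j+1}$ on opposite sides of $B$. The stabilizer of this wall acts cocompactly on it and properly on $\widetilde M$. So these points are joined within the wall by a path whose length is bounded independently of $n$. That path meets $B$.

Thus all the $h^n\delta$ lie within bounded distance of $B$. Since $\langle g\rangle$ acts cocompactly on $B$, proper discontinuity gives $h^r\in\langle g\rangle$ for some $r>0$. The element $h^r$ has a fixed point in $I$, and no nontrivial power of $g$ does. Hence $h^r=1$, and so $h=1$. ∎

## 5. Proof of Theorem A

Proposition 7 implies that the action is faithful. With Lemma 5, this gives part 1.

Let $\varphi$ be a pseudo-Anosov flow on a finite cover of $M$, with fundamental group $\Gamma'$ and orbit space $\mathcal O$. We use the following known facts. A general reference is [BM].

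- **(F1)** The compactification $\mathcal O\cup\partial\mathcal O$ is a closed disc. Each ray in a stable or unstable leaf has an ideal endpoint. The rays from one point have distinct endpoints, and only countably many leaves end at any ideal point [Fe]. A stable and an unstable leaf meet at most once.
- **(F2)** A nontrivial element fixes at most one point of each leaf. Regular periodic points are dense, since $\varphi$ is transitive [Mo]. At such a point, some element of the stabilizer preserves all four rays, contracts one leaf and expands the other.
- **(F3)** If a nontrivial element has more than four fixed points in $\partial\mathcal O$, then it has a fixed point in $\mathcal O$. Its fixed set in $\partial\mathcal O$ is then the closure of the set of endpoints of rays from its fixed points in $\mathcal O$ [BFM, Proposition 3.7].
- **(F4)** The action on $\partial\mathcal O$ has a finite orbit if $\varphi$ is $\mathbb R$-covered, and has all orbits dense otherwise [BFM, LMT].

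Suppose the actions of $\Gamma'$ on $S$ and $\partial\mathcal O$ are semiconjugate. The existence of a finite orbit is a semiconjugacy invariant. So, by Lemma 5 and (F4), both actions have all orbits dense. They are therefore conjugate, and we identify $S$ with $\partial\mathcal O$.

Let $g\in\Gamma'$ be a nontrivial element stabilizing $B_0$. Its fixed points cut $S$ into the ten arcs (3).

**Three consecutive quadrants.** The rays from a fixed point $x\in\mathcal O$ of $g$ divide $\mathcal O$ into at least four *quadrants*. Each ray is $g$-invariant, since $g$ preserves the orientation of $S$ and has a fixed point there. So the ideal arc of each quadrant is a union of closures of arcs $J_k$. By (F1) and (F2), rays from distinct fixed points are disjoint.

Choose a fixed point $x$ and a quadrant $\Omega$ at $x$ whose ideal arc contains as many of the $J_k$ as possible. Suppose another fixed point $y$ lay in a different quadrant at $x$. Then one quadrant at $y$ would contain all the remaining quadrants at $x$, contradicting maximality.

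So all other fixed points lie in $\Omega$, together with their rays. By (F3), the open ideal arc of each of the other quadrants at $x$ is a single $J_k$. There are at least three such quadrants, and they are consecutive.

The distances in $\mathbb Z/10$ between successive entries of (3) are
$$3,\ 1,\ 5,\ 1,\ 3,\ 3,\ 1,\ 5,\ 1,\ 3.$$
No two cyclically successive distances are both less than $3$. Hence two adjacent quadrants at $x$ have open ideal arcs $J_k$ and $J_l$ with $k,l$ at distance at least $3$. Let $r$ be the ray between them. By symmetry, assume $r$ is unstable.

**The contradiction.** A regular stable leaf crossing $r\setminus\{x\}$ has one half in each of the two quadrants. Two such leaves cannot have the same endpoint on the same side of $r$. If they did, uncountably many leaves between them would share it, contrary to (F1). The endpoints therefore vary strictly monotonically along $r$, so they lie in the open arcs $J_k$ and $J_l$.

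By (F2), one such leaf $\ell$ contains a periodic point $y$. Choose $h\ne1$ fixing $y$, preserving its rays, and contracting its unstable leaf. Take a nearby regular stable leaf $\ell'$ that crosses both $r$ and the unstable leaf of $y$.

Then $h$ maps the strip between $\ell$ and $\ell'$ into itself and fixes both endpoints of $\ell$. The ideal boundary of the strip consists of nondegenerate compact arcs $I\subset J_k$ and $I'\subset J_l$. So $hI\subset I$ and $hI'\subset I'$, contradicting Proposition 7.

This proves part 2, in every finite cover. We show at the end of Section 6 that infinitely many manifolds occur. ∎

**Remark 8.** One might require in (U3) that the core lie in an *open* gap. The conjecture fails under that convention too. The marker argument in Lemma 5 shows that all interior leaves of one lifted four-page book see the same arcs. So only countably many points of $S$ are endpoints of gaps. Blow these points up to intervals, equivariantly. For incomparable $\lambda,\mu$, the map $\pi_\lambda$ is constant outside $\pi_\mu^{-1}(q)$ and on the intervals inserted at its two ends. Its core therefore lies in the interior of that gap. The semiconjugacy class is unchanged.

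## 6. Proof of Theorem B

Write $e=e(T\mathcal F)$, and let $\mathrm{PD}:H^2(M;\mathbb Z)\to H_1(M;\mathbb Z)$ be Poincaré duality. The class $e$ evaluates to $-4$ on each outer leaf.

**Lemma 9.** *Let $\rho:\Gamma\to\mathrm{Homeo}^+(S^1)$ have Euler number $-4$ on each outer leaf. Then $\mathrm{PD}(e(\rho)-e)\in\mathbb Zb$.*

*Proof.* Let $\rho_0$ be the action on a universal circle $S$ of $\mathcal F$. Send $(x,s)\in\widetilde M\times S$ to the unit vector at $x$ that points, within the leaf $\lambda$ of $x$, towards $\pi_\lambda(s)$. This map is continuous, equivariant, and of degree one on each circle fibre. Hence $e(\rho_0)=e$.

Consider the group of triples $(\gamma,f,f_0)$, where $f$ and $f_0$ are lifts of $\rho(\gamma)$ and $\rho_0(\gamma)$ to $\mathbb R$. Let $\widehat\Gamma$ be its quotient by the subgroup generated by $(1,T,T)$, where $T$ is the unit translation. This is a central $\mathbb Z$-extension of $\Gamma$ with class $e(\rho)-e$.

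Let $\tau$ be the translation number of $f$ minus that of $f_0$. It is a conjugation-invariant function on $\widehat\Gamma$. Each $\gamma\in\Gamma$ has at most one preimage with $\tau=0$.

Matsumoto's theorem [Ma] says that an action of a closed hyperbolic surface group with Euler number $\pm\chi$ is semiconjugate to a Fuchsian action. So on the stabilizer $H$ of any wall, $\rho$ and $\rho_0$ admit equivariant monotone maps to the same Fuchsian action. Pair the lifts $f,f_0$ that cover the same lift of the Fuchsian element. This gives a homomorphic section $H\to\widehat\Gamma$ on which $\tau=0$. By uniqueness, these sections agree on intersections and are compatible with conjugation.

Let $K=M\setminus(\operatorname{int}V\cup\operatorname{int}V')$, where the interiors are taken before the outer leaves are glued. Then $K$ is a graph of spaces. Its vertex spaces are the five outer leaves, and its edge cylinders are the ten pages.

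The sections above are compatible on the edge groups. Lifting the stable letters arbitrarily therefore lifts $\pi_1K\to\Gamma$ to $\widehat\Gamma$. Thus $e(\rho)-e$ vanishes on $K$, and so comes from
$$H^2(M,K;\mathbb Z)\cong H_1(V\sqcup V';\mathbb Z).$$
The image of this group in $H_1(M;\mathbb Z)$ is $\mathbb Zb$. ∎

Let $\mathcal F'$ be the taut foliation obtained by reversing the sign $\epsilon$ in one of the four books. Put $e'=e(T\mathcal F')$.

**Lemma 10.** $\mathrm{PD}(e'-e)=\pm4b$.

*Proof.* The forms $du+t\beta\,d\theta$, for $-1\le t\le1$, give a homotopy between the two plane fields away from the two core circles $\{z=0\}$ of that book. This homotopy is constant on the boundary of the book.

Near a core, write $z=x+iy$. In the coframe $(dx,dy,d\theta)$, the two forms are $(2x,-2y,\pm\beta)$. Their Gauss maps on a meridian disc, joined by the homotopy on its boundary, form a map $S^2\to S^2$ of degree $\pm1$. Since $\chi(S^2)=2$, each core contributes $\pm2b$ to $\mathrm{PD}(e'-e)$.

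The identity of $Q\times S^1$ identifies the two local models and their oriented cores, and reverses the ambient orientation. Reversing the ambient orientation changes the signs of both the Euler class of a cooriented plane field and the duality map. So the two contributions are equal. ∎

*Proof of Theorem B.* By (M1) and Lemma 10, $\mathrm{PD}(e'-e)=\pm4mc$. With the same sign, define
$$a_j=e\pm2j\,\mathrm{PD}^{-1}(c),\qquad 0\le j\le2m.$$
These classes are even, because the Euler class of a cooriented plane field on $M$ is even.

They lie on the segment from $e$ to $e'$. By Thurston's inequality [Th] and convexity, they have dual norm at most one. They evaluate to $-4$ on each outer leaf, which has genus three. So they have dual norm exactly one.

Suppose $e(\rho)=a_j$ in real cohomology. Lemma 9 shows that $2jc\in\mathbb Zb$ modulo torsion. Applying $\eta$ gives $m\mid2j$. Since $m\ge3$, the class $a=a_1$ is not realized. ∎

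In fact, at most five of the $2m+1$ distinct classes $a_j$ are Euler classes of circle actions. Finally, the number of lattice points in the dual unit ball tends to infinity with $m$, so the construction gives infinitely many manifolds.

## References

- [BFM] T. Barthelmé, S. Frankel, K. Mann, *Orbit equivalences of pseudo-Anosov flows*, arXiv:2211.10505.
- [BM] T. Barthelmé, K. Mann, *Pseudo-Anosov Flows: A Plane Approach*, arXiv:2509.15375.
- [Bu] E. Buckminster, *Cannon–Thurston maps for Anosov foliations*, arXiv:2604.21201.
- [BT] E. Buckminster, S. J. Taylor, *Universal circles for Anosov foliations*, arXiv:2512.10107.
- [Ca] D. Calegari, *Universal circles for quasigeodesic flows*, Geom. Topol. 10 (2006).
- [CD] D. Calegari, N. Dunfield, *Laminations and groups of homeomorphisms of the circle*, Invent. Math. 152 (2003).
- [Fe] S. Fenley, *Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry*, Geom. Topol. 16 (2012).
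- [GY] D. Gabai, M. Yazdi, *The fully marked surface theorem*, Acta Math. 225 (2020).
- [Hu] J. Huang, *Depth-one foliations, pseudo-Anosov flows and universal circles*, preprint, 2024.
- [LMT] M. Landry, Y. Minsky, S. J. Taylor, *Simultaneous universal circles*, arXiv:2412.06986.
- [LT] M. Landry, S. J. Taylor, *The Transverse Finiteness Conjecture for pseudo-Anosov flows via universal circles*, arXiv:2611.33320.
- [Li] Y. Liu, *On the Euler class one conjecture for fillable contact structures*, arXiv:2409.14504.
- [Ma] S. Matsumoto, *Some remarks on foliated $S^1$ bundles*, Invent. Math. 90 (1987).
- [Mo] L. Mosher, *Dynamical systems and the homology norm of a 3-manifold, I*, Duke Math. J. 65 (1992).
- [Th] W. Thurston, *A norm for the homology of 3-manifolds*, Mem. Amer. Math. Soc. 59 (1986).
- [Y1] M. Yazdi, *On Thurston's Euler class-one conjecture*, Acta Math. 225 (2020).
- [Y2] M. Yazdi, *Thurston norm and the Euler class*, arXiv:2604.08096.
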